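\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\sH}{\mathrm{H}}
\newcommand{\rok}{h^{\mathrm{Rok}}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Sym}{\mathrm{Sym}}

\begin{document}

\title[A Krieger theorem for f-invariant entropy]{Generating partitions, bounded orbit equivalence, and a Krieger theorem for f-invariant entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kolmogorov--Sinai entropy is the infimum of the Shannon entropies of generating partitions. Bowen's f-invariant entropy for free group actions is only a lower bound for this infimum, and it can be negative. We show that the classical description is restored when an action is replaced by its bounded orbit equivalence class. For a free ergodic action of a non-cyclic free group with f-invariant entropy $f$, the infimum of Rokhlin entropy over this class is exactly $\max(f,0)$. If $f<0$ then the class contains an action of zero Rokhlin entropy, and if $f$ is finite then every value above the infimum occurs. We deduce an analogue of Krieger's generator theorem, an interpretation of negative entropy as the capacity to absorb a Bernoulli shift, and a characterization of the actions having finite f-invariant entropy. The proofs are based on a method for storing a partition in the edges of the Schreier graph.
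\end{abstract}
\maketitle

\section{Introduction}

The entropy of an aperiodic ergodic transformation says how many symbols are needed to describe it. By a theorem of Rokhlin \cite{Ro} it is the infimum of the Shannon entropies of generating partitions, and by a theorem of Krieger \cite{Kr} there is a $k$-element generating partition whenever the entropy is below $\log k$. For free groups, Bowen \cite{B10a} discovered an invariant, the f-invariant entropy, which shares many formal properties with classical entropy and distinguishes Bernoulli shifts. It has lacked a description of the same kind. It is defined by an alternating sum, it may be negative, and it gives no upper bound on the size of a generating partition. Seward \cite{S12} investigated what this number says about the qualitative behavior of an action, and showed that its finiteness alone has strong consequences. In this paper we determine what the number measures. It is the entropy needed to describe the action when one may first move the edges of its Schreier graph by a bounded distance.

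We need some definitions. Let $G$ be a free group with basis $S$ and finite rank $r=|S|\geq 2$, and let $T=(T^g)_{g\in G}$ be a measure preserving action on a standard probability space $(X,\mu)$. We regard a partition as a measurable function from $X$ to a countable set, and write $\sH$ for Shannon entropy. Put
$$F(T,\beta)=(1-2r)\,\sH(\beta)+\sum_{s\in S}\sH(\beta\vee\beta\circ T^s).$$
If $\alpha$ is a generating partition with $\sH(\alpha)<\infty$, and $\alpha_n$ is the join of the partitions $\alpha\circ T^g$ over all $g$ of word length at most $n$, then the \emph{f-invariant entropy} is
$$f(T)=\lim_{n\to\infty}F(T,\alpha_n)\in[-\infty,\infty).$$
Bowen proved that the sequence is non-increasing and that its limit does not depend on $\alpha$ \cite{B10a}. We say that $f(T)$ is \emph{defined} when such an $\alpha$ exists. The \emph{Rokhlin entropy} $\rok(T)$ of an ergodic action is the infimum of $\sH(\alpha)$ over all generating partitions $\alpha$ \cite{S19}. One always has $f(T)\leq\rok(T)$.

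A free action $U$ of $G$ on $(X,\mu)$ is a \emph{bounded rewiring} of a free action $T$ if there is a finite set $K\subseteq G$ such that
$$U^sx\in\{T^gx : g\in K\}\quad\text{and}\quad T^sx\in\{U^gx : g\in K\}$$
for all $s\in S$ and almost all $x$. Two actions are \emph{boundedly orbit equivalent} if one is conjugate to a bounded rewiring of the other. Bowen and Lin \cite{BL} proved that such actions have the same f-invariant entropy. We study the set
$$\E(T)=\{\rok(U) : U\text{ is boundedly orbit equivalent to }T\}.$$

\begin{thm}\label{INTRO MAIN}
Let $T$ be a free ergodic action of a finitely generated non-cyclic free group, and assume that $f(T)$ is defined. Then
$$\inf\E(T)=\max\big(f(T),0\big).$$
Moreover:
\begin{enumerate}
\item[\rm (i)] if $-\infty\leq f(T)<0$ then $0\in\E(T)$;
\item[\rm (ii)] if $-\infty<f(T)<0$ then $\E(T)=[0,\infty)$;
\item[\rm (iii)] if $f(T)\geq0$ then $\E(T)$ is either $[f(T),\infty)$ or $(f(T),\infty)$.
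\end{enumerate}
\end{thm}

The inequality $\inf\E(T)\geq f(T)$ is immediate from the Bowen--Lin theorem. Our contribution is the reverse inequality together with (i)--(iii). No mixing or Markov property is assumed. When $f(T)$ is finite and $\mu$ has no atoms, even freeness is automatic by \cite[Theorem 1.1]{S12}.

The first consequence is a form of Krieger's theorem.

\begin{cor}\label{INTRO KRIEGER}
Let $T$ be as in Theorem \ref{INTRO MAIN} and let $\bar p$ be a probability vector. If $\sH(\bar p)>\max(f(T),0)$, then some bounded rewiring of $T$ has a generating partition with distribution $\bar p$. If $\sH(\bar p)<f(T)$, then none does. In particular, if $k\geq2$ and $f(T)<\log k$, then some bounded rewiring of $T$ has a $k$-element generating partition.
\end{cor}

The second consequence explains the negative values. They measure how much independent randomness an action can absorb. Write $B_t$ for a Bernoulli shift over $G$ whose base has entropy $t\in(0,\infty)$.

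\begin{cor}\label{INTRO NEG}
Let $T$ be as in Theorem \ref{INTRO MAIN}. Then $T\times B_t$ is boundedly orbit equivalent to an action of zero Rokhlin entropy if $t<-f(T)$, and it is not if $t>-f(T)$. In particular, $f(T)$ is finite if and only if, for some $t$, every action boundedly orbit equivalent to $T\times B_t$ has positive Rokhlin entropy.
\end{cor}

This gives a necessary and sufficient condition for the finiteness hypothesis of \cite{S12}. We also obtain a definition of f-invariant entropy in which the free basis plays no role.

\begin{cor}\label{INTRO FORMULA}
For $T$ as in Theorem \ref{INTRO MAIN},
\begin{equation}\label{EQ FORMULA}
f(T)=\inf_{t>0}\big(\inf\E(T\times B_t)-t\big).
\end{equation}
On the class of these actions, $f$ is the largest invariant $\Phi$ of bounded orbit equivalence which satisfies $\Phi(T)\leq\rok(T)$ and $\Phi(T\times B_t)=\Phi(T)+t$.
\end{cor}

The right side of \eqref{EQ FORMULA} makes sense for every finitely generated infinite group. For amenable groups it equals Kolmogorov--Sinai entropy, by \cite{Au} and \cite{ST}. So a single formula produces both invariants.

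Austin \cite{Au} proved that bounded orbit equivalence preserves entropy for finitely generated amenable groups, and Kerr and Li \cite{KL} proved the corresponding statement for maximum sofic entropy over a class of groups which includes many non-amenable ones. Austin asked whether, in general, such an equivalence forces a relation between Rokhlin entropies \cite[Question 10.1]{Au}. For bounded orbit equivalences between free group actions of finite f-invariant entropy, Theorem \ref{INTRO MAIN} says that the only restriction, apart from the endpoint, is the common lower bound $\max(f,0)$. The closest earlier interpretation of $f$ is Bowen's formula \cite{B10c}, which expresses it as the growth rate of the expected number of models on a random finite graph. In a similar spirit, Delgosha and Anantharam \cite{DA} compress finite marked graphs at the rate given by the related Bordenave--Caputo entropy. Those results are about counting finite objects, whereas we construct generating partitions on the probability space itself.

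Theorem \ref{INTRO MAIN} is an analogue of the generator theorems and not of Ornstein's isomorphism theorem. We show in Proposition \ref{PROP EX} that both alternatives in (iii) occur, so $f$ is not a complete invariant of bounded orbit equivalence. When $f(T)=-\infty$ we do not determine $\E(T)$ beyond (i).

Here is the idea of the proof. Fix $a\in S$ and put $S_0=S\setminus\{a\}$. For a finite partition $\beta$ set
$$I(T,\beta)=\sum_{s\in S_0}\big(\sH(\beta)-\sH(\beta\circ T^s/\beta)\big),$$
where the slash denotes conditioning. Then
\begin{equation}\label{EQ SPLIT}
F(T,\beta)=\sH(\beta\circ T^a/\beta)-I(T,\beta).
\end{equation}
The first term bounds the cost of describing $\beta$ along the orbits of $T^a$. We show that the second is a storage capacity. Cut the orbits of $T^a$ into blocks of length $N$, and permute the $s$-edges leaving each block, for $s\in S_0$. There are about $e^{NI}$ ways to do this which can be undone by anyone who knows $\beta$, and the choice made can be read off with the help of a partition of negligible entropy. We use this memory to store $\beta$ itself. If $F(T,\beta)<0$ there is room to spare, and we use it to store the auxiliary partition, then the partition needed to read that one, and so on.

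Moving the edges of one generator along the orbits of another is a known device. It appears in Bowen's work on orbit equivalence of Bernoulli shifts \cite{B11}, and it is an instance of the edge sliding of Miller and Tserunyan \cite{MT}. Our way of writing into the memory is the random binning used in information theory for channels whose state is known only to the sender \cite{GP}.

\subsection*{Organization}
Section \ref{SEC PRE} collects notation and the results we quote. In Section \ref{SEC ERG} we reduce to the case where $T^a$ is ergodic. Section \ref{SEC STORE} contains the storage construction. In Section \ref{SEC MAIN} we use it to lower Rokhlin entropy, show how to raise Rokhlin entropy, and prove Theorem \ref{INTRO MAIN} and its corollaries. We finish that section with an example in which the infimum is not attained.

\section{Preliminaries}\label{SEC PRE}

We keep the notation $G$, $S$, $r$, $a$, $S_0$ from the introduction, and we ignore null sets. Bounded rewiring is an equivalence relation, and it preserves orbits and hence ergodicity. We write $\Sigma_T(\alpha)$ for the smallest $T$-invariant $\sigma$-algebra making $\alpha$ measurable. A set $A$ is identified with the partition $\{A,X\setminus A\}$, so that $\sH(A)\leq\mu(A)\log(e/\mu(A))$.

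When all actions under discussion agree on the generator $a$, we write $a$ for the transformation $T^a$. We then write $\Sigma_a(\alpha)$ for the $a$-invariant $\sigma$-algebra generated by $\alpha$, and $h_a(\alpha)$ for the entropy rate of $\alpha$ under $a$. Recall that $h_a(\alpha)\leq\sH(\alpha\circ a/\alpha)$. If $\xi$ is constant off $A$ and takes at most $k$ values on $A$, then
\begin{equation}\label{EQ SMALL}
\sH(\xi)\leq\sH(A)+\mu(A)\log k\quad\text{and}\quad h_a(\xi)\leq h_a(A)+\mu(A)\log k.
\end{equation}

A \emph{tower} of height $L$ with base $A$ is a disjoint union $R=\bigcup_{0\leq i<L}a^iA$. Its \emph{columns} are the sets $\{a^ix : 0\leq i<L\}$ with $x\in A$, and a \emph{subtower} is a measurable union of columns. We use Rokhlin's lemma in its strong form \cite{Sh}: if $a$ is ergodic and aperiodic, there are towers of any given height, with measure arbitrarily close to $1$, whose base is independent of a given finite partition. We also use the fact that a Borel graph of degree at most $d$ has a proper Borel coloring with $d+1$ colors \cite{KST}.

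We rely on the following two theorems.

\begin{thm}[Bowen--Lin, {\cite[Theorem 1.1]{BL}}]\label{THM BL}
If two free actions of $G$ are boundedly orbit equivalent and their f-invariant entropies are defined, then these are equal.
\end{thm}

\begin{thm}[Seward, \cite{S19}]\label{THM SEWARD}
If $T$ is a free ergodic action of $G$ and $\bar p$ is a probability vector with $\rok(T)<\sH(\bar p)$, then $T$ has a generating partition with distribution $\bar p$. In particular, $T$ has a finite generating partition whenever $f(T)$ is defined.
\end{thm}

Our lower bounds on Rokhlin entropy come from the next lemma, a form of Bowen's inequality for factors \cite{B10c}.

\begin{lem}\label{LEM LOWER}
If $T$ is ergodic and $f(T)$ is defined, then $\rok(T)\geq f(T)-F(T,\zeta)$ for every finite partition $\zeta$.
\end{lem}

\begin{proof}
For any $\beta$, the quantity $\sH(\beta)-F(T,\beta)$ is the sum over $s\in S$ of the mutual information between $\beta$ and $\beta\circ T^s$. It therefore does not decrease when $\beta$ is refined. So if $\alpha$ is generating and $\sH(\alpha)<\infty$, then $f(T)\leq F(T,\zeta\vee\alpha)\leq F(T,\zeta)+\sH(\alpha)$.
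\end{proof}

All of our rewirings are obtained by sliding edges, as in \cite{MT}.

\begin{lem}\label{LEM SLIDE}
Let $T$ be free, let $S=S_1\sqcup S_2$, and let $K\subseteq\langle S_1\rangle$ be finite. For $s\in S_2$ let $\sigma_s$ and $\tau_s$ be measure preserving bijections which send each $x$ into $\{T^gx : g\in K\}$. Put $U^s=T^s$ for $s\in S_1$ and $U^s=\tau_sT^s\sigma_s$ for $s\in S_2$. Then $U$ is a bounded rewiring of $T$.
\end{lem}

\begin{proof}
The Schreier graph of $T$ on an orbit is a tree. The $\langle S_1\rangle$-orbits are subtrees, and collapsing them gives another tree. In the Schreier graph of $U$ these subtrees are unchanged. For $s\in S_2$, the edge from $y$ to $T^sy$ is replaced by the edge from $\sigma_s^{-1}y$ to $\tau_sT^sy$, which joins the same two subtrees. Hence the new graph is a tree, and $U$ is free. Boundedness follows from the definition of $U^s$ and from $T^s=\tau_s^{-1}U^s\sigma_s^{-1}$.
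\end{proof}

A \emph{shuffle} is a measure preserving bijection of the form $\sigma x=a^{n(x)}x$ with $n$ bounded. We call $n$ its \emph{displacement}.

\begin{lem}\label{LEM GEN}
Let $U$ be a bounded rewiring of $T$ and let $\alpha$ be generating for $T$.
\begin{enumerate}
\item[\rm (i)] There is a finite partition $\zeta$ such that $\alpha\vee\zeta$ is generating for $U$.
\item[\rm (ii)] Suppose that $U^a=T^a$ and $U^s=\tau_sT^s\sigma_s$ for $s\in S_0$, where the $\sigma_s$ and $\tau_s$ are shuffles. If $\alpha$ and the displacements of these shuffles are $\Sigma_U(\gamma)$-measurable, then $\gamma$ is generating for $U$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Sigma$ be a $U$-invariant $\sigma$-algebra, and let $\phi x=U^{c(x)}x$ be a bijection with $c$ measurable for $\Sigma$. Then $\phi$ and $\phi^{-1}$ preserve $\Sigma$, since
$$\phi A=\bigcup_gU^g(A\cap\{c=g\}),\qquad\phi^{-1}A=\bigcup_g\big(\{c=g\}\cap(U^g)^{-1}A\big).$$
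For (i), apply this to the maps $T^s$, letting $\zeta$ record the corresponding functions $c$. For (ii), apply it to the shuffles. In each case the $\sigma$-algebra in question is $T$-invariant and makes $\alpha$ measurable.
\end{proof}

By (i) and Theorem \ref{THM BL}, if $f(T)$ is defined then every bounded rewiring $U$ of $T$ has $f(U)$ defined and equal to $f(T)$.

Finally, we restate the classical generator theorems in the form we need.

\begin{lem}\label{LEM CLASSICAL}
Let $a$ be ergodic and aperiodic, and let $\xi$ be a finite partition.
\begin{enumerate}
\item[\rm (i)] For each $\eta>0$ there is a partition $\xi'$ such that $\sH(\xi')<h_a(\xi)+\eta$ and $\xi$ is $\Sigma_a(\xi')$-measurable.
\item[\rm (ii)] If $h_a(\xi\vee M)<\mu(M)\log k$, then there is $p:X\to\{0,1,\ldots,k\}$ such that $p^{-1}(0)=X\setminus M$ and $\xi$ is $\Sigma_a(p)$-measurable.
\end{enumerate}
\end{lem}

\begin{proof}
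(i). Choose sets $A_n$ with $0<\mu(A_n)\to0$ and $\sum_n\sH(A_n)<\eta/2$. The factor generated by $\xi$ and the $A_n$ is aperiodic and has entropy less than $h_a(\xi)+\eta/2$. Apply Rokhlin's theorem \cite{Ro} to it.

(ii). Pass to the factor generated by $\xi\vee M$. By Abramov's formula the first return map to $M$ has entropy less than $\log k$. By Krieger's theorem \cite{Kr} it has a generating partition with at most $k$ classes. (If the factor is finite, use one point and its complement.) Let $p$ be this partition on $M$, and $0$ elsewhere. Then $\Sigma_a(p)$ contains every subset of $M$ belonging to the factor, and the translates of $M$ cover $X$.
\end{proof}

\section{An Ergodic Generator}\label{SEC ERG}

Miller and Tserunyan \cite{MT} showed that the generators of a free ergodic action can be made ergodic by an orbit equivalence. We need this for one generator, but with bounded cocycles. Like Wr\'obel \cite{W}, we use Baire category in a space of edge slidings. Density is proved by a random perturbation, which we then derandomize as in \cite{AW}.

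\begin{prop}\label{PROP ERG}
Every free ergodic action $T$ of $G$ has a bounded rewiring $U$ for which $U^a$ is ergodic.
\end{prop}

\begin{proof}
For each $s\in S_0$, partition $X$ into three sets $D$ satisfying $D\cap T^sD=\varnothing$. List all of the resulting pairs $(s,D)$ as $(s_k,D_k)$, $1\leq k\leq m$. Let $\mathcal W$ be the space of measurable maps $\omega:X\to\{0,1\}^m$, with the complete metric $\mu(\omega\neq\omega')$. For $\omega\in\mathcal W$, let $\phi_k$ be the involution which exchanges $x$ and $T^{s_k}x$ when $x\in D_k$ and $\omega_k(x)=1$, and fixes all other points. Set
$$a_\omega=T^a\phi_1\cdots\phi_m.$$
By Lemma \ref{LEM SLIDE}, replacing $T^a$ with $a_\omega$ gives a bounded rewiring of $T$.

For an indicator function $\chi$ and $\epsilon>0$, let $\mathcal O(\chi,\epsilon)$ be the set of $\omega$ such that
$$\Big\|\frac1n\sum_{i<n}\chi\circ a_\omega^i-\int\chi\,d\mu\Big\|_1<\epsilon\quad\text{for some }n.$$
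This set is open, because $\mu(a_\omega\neq a_{\omega'})\leq2m\,\mu(\omega\neq\omega')$. For $\omega\in\mathcal O(\chi,\epsilon)$, the conditional expectation of $\chi$ on the $a_\omega$-invariant sets is within $\epsilon$ of a constant. So $a_\omega$ is ergodic if $\omega$ lies in $\mathcal O(\chi,1/j)$ for all $j$ and all $\chi$ in a countable dense family. It suffices to show that each $\mathcal O(\chi,\epsilon)$ is dense.

Fix $\omega$, $\chi$, and $0<\delta<1$. Give $\Omega=(\{0,1\}^m)^G$ the product measure under which each bit equals $1$ with probability $\delta$, and the action $(g\eta)(h)=\eta(hg)$. The diagonal action $\tilde T$ on $X\times\Omega$ is free and ergodic. Carry out the construction above for $\tilde T$, using the sets $D_k\times\Omega$ and the map $(x,\eta)\mapsto\omega(x)+\eta(1_G)\bmod2$. Call the resulting transformation $\tilde a$, and continue to write $\phi_k$ for the involutions. Let $\psi$ be the limit of the ergodic averages under $\tilde a$ of the function $(x,\eta)\mapsto\chi(x)$. We claim that $\psi$ is constant.

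Identify the orbit of $(x,\eta)$ with $G$ via $g\mapsto\tilde T^g(x,\eta)$. Then $\tilde a$ becomes a permutation $P$ of $G$ with infinite orbits. Almost surely, for every $g$, the averages of $h\mapsto\chi(T^hx)$ along the forward and the backward $P$-orbit of $g$ converge to a common limit, namely $\psi(g)$. Changing one bit of $\eta$ preserves null sets. So almost surely the forward and backward limits still agree after any one bit is changed.

Fix $k$ and $g$ with $T^gx\in D_k$, and change the bit $\eta_k(g)$. This replaces $P$ with $P'=P\circ(u\ v)$, where $(u\ v)$ is the transposition of
$$u=\theta^{-1}(g)\quad\text{and}\quad v=\theta^{-1}(s_kg),\qquad\theta=\phi_{k+1}\cdots\phi_m.$$
The points $u$ and $v$ are distinct and lie in one $\langle S_0\rangle$-orbit. Since the rewired action is free, they lie in different $P$-orbits. Hence the backward $P'$-orbit of $u$ is the backward $P$-orbit of $u$, while the forward $P'$-orbit of $u$ is $Pv,P^2v,\ldots$. It follows that $\psi(u)=\psi(v)$.

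Thus $\psi\circ\theta^{-1}$ is constant on each pair $\{y,\tilde T^{s_k}y\}$ with $y\in D_k\times\Omega$. If $\psi$ itself is constant on the corresponding pairs for all indices greater than $k$, then $\psi\circ\theta^{-1}=\psi$. By downward induction on $k$, we find that $\psi$ is invariant under every $\tilde T^s$ with $s\in S_0$ and under every $\phi_k$. As it is $\tilde a$-invariant, it is also $\tilde T^a$-invariant. The claim follows by ergodicity.

Choose $n$ so that the $n$th ergodic average of $\chi$ under $\tilde a$ is within $\delta$ of $\int\chi\,d\mu$ in $L^1(X\times\Omega)$. This average depends only on $x$ and on the restriction of $\eta$ to some finite set $K\subseteq G$. Choose a finite partition $\kappa$ of $X$ such that the points $T^gx$, $g\in K$, always lie in distinct classes. Assign to the classes independent random vectors $z(\cdot)\in\{0,1\}^m$ distributed like $\eta(1_G)$, and put $\omega_z=\omega+z\circ\kappa\bmod2$. For each $x$, the family $(z(\kappa(T^gx)))_{g\in K}$ is distributed like $\eta|_K$. By Fubini's theorem the expectation of
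$$\Big\|\frac1n\sum_{i<n}\chi\circ a_{\omega_z}^i-\int\chi\,d\mu\Big\|_1+\mu(\omega_z\neq\omega)$$
is at most $(m+1)\delta$. So some $z$ achieves this bound. Since $\delta$ was arbitrary, $\mathcal O(\chi,\epsilon)$ is dense.
\end{proof}

\section{Storing Information in Edges}\label{SEC STORE}

In this section $T$ is a free action for which $a=T^a$ is ergodic, and $\beta$ is a finite partition with $I=I(T,\beta)>0$.

Given $N$ and $x\in X$, define the words
$$w_x=\big(\beta(a^ix)\big)_{0\leq i<N},\qquad u_x=\big(\beta(T^sa^ix)\big)_{s\in S_0,\ 0\leq i<N}.$$
Thus $w_x$ lists the labels on a block, and $u_x$ lists the labels at the far ends of the edges leaving it. Let $\Sym(N)$ be the group of permutations of $\{0,\ldots,N-1\}$. If $u$ is indexed by pairs $(s,i)$ and $\pi=(\pi_s)\in\Sym(N)^{S_0}$, we write $u\pi$ for the \emph{rearrangement} $(u\pi)(s,i)=u(s,\pi_s(i))$.

The first lemma provides many rearrangements which can be undone.

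\begin{lem}\label{LEM WORDS}
Let $0<\delta<I$. For all large $N$ there are a set $\mathcal G$ of pairs $(w,u)$, and sets $\Pi(w,u)\subseteq\Sym(N)^{S_0}$ for $(w,u)\in\mathcal G$, such that:
\begin{enumerate}
\item[\rm (i)] $\mu(\{x : (w_x,u_x)\in\mathcal G\})>1-\delta^2$;
\item[\rm (ii)] each $\Pi(w,u)$ has $Q=\lceil e^{N(I-\delta)}\rceil$ elements;
\item[\rm (iii)] the map $(w,u,\pi)\mapsto(w,u\pi)$ is injective on the triples with $(w,u)\in\mathcal G$ and $\pi\in\Pi(w,u)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $t=\delta/3$ and $J=\sum_{s\in S_0}\sH(\beta\circ T^s/\beta)$, so that $I+J=(r-1)\sH(\beta)$. Let $P_s(\,\cdot\mid\cdot\,)$ be the conditional distribution of $\beta\circ T^s$ given $\beta$. Let $\mathcal G$ consist of the pairs $(w,u)$ such that
$$\prod_{s\in S_0}\prod_{i<N}P_s\big(u(s,i)\mid w(i)\big)\geq e^{-N(J+t)}$$
and $u$ has at least $e^{N(I+J-t)}$ distinct rearrangements. By the ergodic theorem, for almost every $x$ the first condition holds for $(w_x,u_x)$ once $N$ is large. Also the letter frequencies in each row $u_x(s,\cdot)$ converge to the distribution of $\beta$, so by Stirling's formula the second condition holds as well. This gives (i).

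Fix $w$. The displayed product is a probability distribution in $u$, so at most $e^{N(J+t)}$ words $u$ satisfy $(w,u)\in\mathcal G$. For large $N$ we have $Q\leq e^{N(I-2t)}$, and hence $Qe^{N(J+t)}\leq e^{N(I+J-t)}$. We may therefore go through these words $u$ one at a time and select $Q$ distinct rearrangements of each, never selecting a word twice. Let $\Pi(w,u)$ contain one $\pi$ for each rearrangement selected for $u$.
\end{proof}

The second lemma lets us tell the edges leaving a block apart at almost no cost.

\begin{lem}\label{LEM SEP}
Let $N\geq1$ and $\eta>0$. There is a finite partition $\kappa$ with $h_a(\kappa)<\eta$ such that, for all $x$ outside a set of measure less than $\eta$ and every $s\in S_0$, the values $\kappa(T^sa^ix)$, $0\leq i<N$, are distinct.
\end{lem}

\begin{proof}
Choose $q$ with $rN^2/q<\eta/2$, and then a set $A$ of positive measure with $\sH(A)+\mu(A)\log q<\eta$. Let $\ell(x)=a^{-k}x$, where $k\geq0$ is least with $a^{-k}x\in A$. If $s\in S_0$ and $i\neq j$, then $sa^{i-j}s^{-1}\notin\langle a\rangle$. By freeness, $T^sa^ix$ and $T^sa^jx$ lie in different $a$-orbits, so they have different images under $\ell$. Choose a finite partition of $A$ so fine that, for $x$ outside a set of measure $\eta/2$, it separates all of these pairs of images with $i,j<N$.

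Color the classes of this partition independently and uniformly with $q$ colors, and let $\kappa(x)$ be the color of $\ell(x)$. The expected measure of the set where the conclusion fails is less than $\eta$, so some coloring works. Since $\kappa(x)=\kappa(a^{-1}x)$ for $x\notin A$, we have $h_a(\kappa)\leq\sH(A)+\mu(A)\log q<\eta$.
\end{proof}

We now show that the edges leaving a tower $R$ can store a process of entropy rate nearly $I\mu(R)$. It is important that the bound $N$ on the displacements does not depend on the size of the tower.

\begin{prop}\label{PROP STORE}
Let $0<\epsilon<1$. There is $N$ such that, for every $0<\rho\leq1-\epsilon$, there are towers $R_0$ of measure $\rho$ and arbitrarily large height with the following property.

Let $R$ be a subtower of $R_0$ with $\mu(R)\geq\rho/2$, and let $\xi$ be a finite partition. Then there are a finite partition $\gamma$ and shuffles $\sigma_s$, $s\in S_0$, which fix every point outside $R$ and have displacements less than $N$ in absolute value, such that
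\begin{equation}\label{EQ STORE}
h_a(\gamma)\leq\max\big(h_a(\xi)-I\mu(R),\,0\big)+\epsilon\mu(R).
\end{equation}
Moreover, if $U$ is any action with $U^a=a$ and $U^sx=T^s\sigma_sx$ for all $x\in R$ and $s\in S_0$, then:
\begin{enumerate}
\item[\rm (i)] $\xi$ is $\Sigma_U(\gamma)$-measurable;
\item[\rm (ii)] the displacements of the $\sigma_s$ are $\Sigma_U(\gamma\vee\beta)$-measurable.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $\delta>0$ with $\delta<I/2$ and $(3I+8)\delta\leq\epsilon$. Choose $N$ so large that Lemma \ref{LEM WORDS} applies, that $\log2<\delta N$, and that $K=\lceil e^{N(I-2\delta)}\rceil$ satisfies $Ke^{-Q/K}<\delta$. Call $x$ \emph{typical} if $(w_x,u_x)\in\mathcal G$.

\emph{The tower.} Given $\rho$, let $L=mN$ be any multiple of $N$ with
\begin{equation}\label{EQ TALL}
\frac1L\log\frac{2eL}{\rho}<\delta.
\end{equation}
Take a tower of height $L$ and measure greater than $1-\delta$, whose base is independent of the partition recording which of the points $a^{kN}x$, $0\leq k<m$, are typical. On the base, the average proportion of atypical points among these is less than $\delta^2$. Discard the columns in which the proportion exceeds $\delta$. By Markov's inequality, what remains has measure greater than $1-2\delta\geq\rho$. Let $R_0$ be a subtower of it with measure $\rho$.

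Now let $R$ and $\xi$ be given, and let $A$ be the base of $R$. By \eqref{EQ TALL} we have $\sH(A)\leq\delta\mu(R)$. Put $M_0=\bigcup_{k<m}a^{kN}A$. Then $\mu(M_0)=\mu(R)/N$, and the \emph{blocks} $\{a^ix : 0\leq i<N\}$, $x\in M_0$, partition $R$.

\emph{The code.} Take $\kappa$ from Lemma \ref{LEM SEP} with $\eta=\delta\mu(M_0)$, and set
$$v_x=\big(\kappa(T^sa^ix)\big)_{s\in S_0,\ 0\leq i<N}.$$
Let $M_1$ be the set of typical $x\in M_0$ for which each row $v_x(s,\cdot)$ has distinct entries. Then $\mu(M_1)\geq(1-2\delta)\mu(M_0)$. For $x\in M_1$, the $Q$ words $v_x\pi$ with $\pi\in\Pi(w_x,u_x)$ are distinct.

Let $\Psi$ be a uniformly random function from the finite set of all words indexed by pairs $(s,i)$, with letters in the range of $\kappa$, to $\{1,\ldots,K\}$. For fixed $x\in M_1$, the probability that $\Psi$ omits some value on those $Q$ words is at most $K(1-1/K)^Q<\delta$. So we can fix $\Psi$ in such a way that
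$$M=\big\{x\in M_1 : \{\Psi(v_x\pi) : \pi\in\Pi(w_x,u_x)\}=\{1,\ldots,K\}\big\}$$
has measure at least $(1-3\delta)\mu(M_0)$. By \eqref{EQ SMALL} and the choice of $K$,
\begin{align}
h_a(M)&\leq\sH(A)+\mu(M_0)\log2\leq2\delta\mu(R),\label{EQ M}\\
\mu(M)\log K&\geq(1-3\delta)(I-2\delta)\mu(R)\geq\big(I-(3I+2)\delta\big)\mu(R).\label{EQ CAP}
\end{align}

\emph{Writing.} Let $K'$ be the least positive integer with
$$h_a(\xi)+h_a(M)<\mu(M)\log(KK').$$
Either $K'=1$, or $K'\leq2(K'-1)$ and the inequality fails for $K'-1$. In both cases \eqref{EQ M} and \eqref{EQ CAP} give
\begin{align*}
\mu(M)\log K'&\leq\max\big(h_a(\xi)+h_a(M)-\mu(M)\log K,\,0\big)+\mu(M)\log2\\
&\leq\max\big(h_a(\xi)-I\mu(R),\,0\big)+(3I+5)\delta\mu(R).
\end{align*}
By Lemma \ref{LEM CLASSICAL}(ii) there are functions $p:M\to\{1,\ldots,K\}$ and $p':M\to\{1,\ldots,K'\}$, both extended by $0$ off $M$, such that $\xi$ is $\Sigma_a(p\vee p')$-measurable. We will store $p$ in the edges and keep $p'$ as a label.

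For $x\in M$, let $\pi^x$ be the lexicographically first $\pi\in\Pi(w_x,u_x)$ with $\Psi(v_x\pi)=p(x)$. Define
$$\sigma_s(a^ix)=a^{\pi^x_s(i)}x\qquad(x\in M,\ 0\leq i<N),$$
and let $\sigma_s$ fix all other points. Put $\gamma=\kappa\vee p'$. By \eqref{EQ SMALL},
$$h_a(\gamma)\leq\delta\mu(R)+h_a(M)+\mu(M)\log K'.$$
Together with the estimates above and $(3I+8)\delta\leq\epsilon$, this proves \eqref{EQ STORE}.

\emph{Reading.} Let $U$ be as in the statement. The set $M=\{p'\neq0\}$ is $\gamma$-measurable, and for $x\in M$ we have
$$\big(\kappa(U^sa^ix)\big)_{s,i}=v_x\pi^x,\qquad\big(\beta(U^sa^ix)\big)_{s,i}=u_x\pi^x.$$
Applying $\Psi$ to the first word gives $p(x)$. Hence $p$ is $\Sigma_U(\gamma)$-measurable. So is $p'$, and (i) follows because $U^a=a$. By Lemma \ref{LEM WORDS}(iii), the second word together with $w_x$ determines $\pi^x$. This proves (ii).
\end{proof}

\section{Rokhlin Entropy of Rewirings}\label{SEC MAIN}

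We first lower Rokhlin entropy by storing a generating partition in the edges.

\begin{prop}\label{PROP DOWN}
Let $T$ be a free action for which $T^a$ is ergodic, and let $\beta$ be a finite generating partition with $I(T,\beta)>0$. Then $\inf\E(T)\leq\max(F(T,\beta),0)$. If $F(T,\beta)<0$ then $0\in\E(T)$.
\end{prop}

\begin{proof}
Write $I=I(T,\beta)$. By \eqref{EQ SPLIT} we have $h_a(\beta)-I\leq F(T,\beta)$.

Let $0<\epsilon<1$. Apply Proposition \ref{PROP STORE} with $\rho=1-\epsilon$, $R=R_0$, and $\xi=\beta$. Put $U^a=a$ and $U^s=T^s\sigma_s$ for $s\in S_0$. This is a bounded rewiring by Lemma \ref{LEM SLIDE}. By part (i) of the proposition, $\beta$ is $\Sigma_U(\gamma)$-measurable, and then by part (ii) so are the displacements. Hence $\gamma$ is generating for $U$ by Lemma \ref{LEM GEN}(ii). By Lemma \ref{LEM CLASSICAL}(i) and \eqref{EQ STORE},
$$\rok(U)\leq h_a(\gamma)\leq\max\big(F(T,\beta)+\epsilon I,\,0\big)+\epsilon.$$
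Letting $\epsilon\to0$ proves the first claim.

Now assume that $F(T,\beta)<0$, so that $h_a(\beta)<I$. Choose $\epsilon$ so small that $\theta=2\epsilon/I$ satisfies
$$\theta\leq1/7\quad\text{and}\quad h_a(\beta)\leq(1-\epsilon)(1-4\theta)I.$$
Let $N$ be given by Proposition \ref{PROP STORE} for this $\epsilon$. For $j\geq1$ put $\rho_j=(1-\epsilon)\theta^{j-1}$, and take towers $R_j'$ from the proposition with measures $\rho_j$ and heights $L_1\leq L_2\leq\cdots$.

Let $R_j$ be the union of those columns of $R_j'$ which meet no $R_k'$ with $k>j$. The towers $R_j$ are pairwise disjoint. If $A_k$ is the base of $R_k'$, then a column of $R_j'$ which meets $R_k'$ is contained in $\bigcup_{-L_j<i<L_k+L_j}a^iA_k$. This set has measure at most $3\rho_k$. Therefore
$$\mu(R_j)\geq\rho_j-3\sum_{k>j}\rho_k\geq\Big(1-\frac72\theta\Big)\rho_j\geq\frac{\rho_j}2.$$
In particular $h_a(\beta)\leq I\mu(R_1)$.

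Set $\gamma_0=\beta$. Suppose that $\gamma_{j-1}$ is a finite partition with $h_a(\gamma_{j-1})\leq I\mu(R_j)$. Apply Proposition \ref{PROP STORE} with $R=R_j$ and $\xi=\gamma_{j-1}$. We obtain shuffles $\sigma_{s,j}$ of $R_j$ and a finite partition $\gamma_j$ with
$$h_a(\gamma_j)\leq\epsilon\rho_j=I\rho_{j+1}/2\leq I\mu(R_{j+1}).$$
So the construction continues for all $j$. Let $\sigma_s$ agree with $\sigma_{s,j}$ on $R_j$ for each $j$, and fix all other points. Its displacement is less than $N$ in absolute value. Hence $U^a=a$ and $U^s=T^s\sigma_s$ define a bounded rewiring $U$, to which conclusions (i) and (ii) of the proposition apply for every $j$.

Fix $j$. By (i), the partitions $\gamma_{j-1},\gamma_{j-2},\ldots,\gamma_0=\beta$ are all $\Sigma_U(\gamma_j)$-measurable. By (ii), so are the displacements of the $\sigma_{s,i}$ for $i\leq j$. Let $\zeta_j$ record the displacements of the $\sigma_s$ on $\bigcup_{k>j}R_k$, and let it be zero elsewhere. By Lemma \ref{LEM GEN}(ii), $\gamma_j\vee\zeta_j$ is generating for $U$. The partition $\zeta_j$ takes at most $(2N)^{r-1}$ values and vanishes outside a set whose measure tends to $0$, so $\sH(\zeta_j)\to0$ by \eqref{EQ SMALL}. Thus, by Lemma \ref{LEM CLASSICAL}(i),
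\[\rok(U)\leq\epsilon\rho_j+\sH(\zeta_j)\longrightarrow0.\qedhere\]
\end{proof}

To raise Rokhlin entropy we sort the edges instead. This creates a factor with very negative f-invariant entropy, which the rest of the action must compensate for.

\begin{prop}\label{PROP UP}
If $T$ is free and ergodic and $f(T)$ is defined and finite, then $[\rok(T),\infty)\subseteq\E(T)$.
\end{prop}

\begin{proof}
Fix $b\in S_0$ and $k\in\N$, and let $\beta:X\to\{1,\ldots,k\}$ be uniformly distributed. Since $a$ is aperiodic, for each $N$ there is a tower of height $N$ and measure at least $1-1/N$. Choose shuffles $\sigma$ and $\tau$, which permute each column and fix the points outside the tower, such that
$$\zeta_1=\beta\circ\sigma\quad\text{and}\quad\zeta_2=\beta\circ(T^b)^{-1}\circ\tau^{-1}$$
are non-decreasing along every column. Let $U$ be the bounded rewiring obtained by replacing $T^b$ with $\tau T^b\sigma$, and put $\zeta=\zeta_1\vee\zeta_2$.

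We have $\zeta_2\circ U^b=\zeta_1$. So $\zeta$ and $\zeta\circ U^b$ both refine $\zeta_1$, and $I(U,\zeta)\geq\sH(\zeta_1)=\log k$. On the other hand $\mu(\zeta\circ a\neq\zeta)\leq(2k+2)/N$, so we may fix $N$ with $\sH(\zeta\circ a/\zeta)\leq1$. By \eqref{EQ SPLIT}, Lemma \ref{LEM LOWER}, and Theorem \ref{THM BL},
$$\rok(U)\geq f(U)-F(U,\zeta)\geq f(T)+\log k-1.$$

Choose an increasing family of subtowers $R_t$, $0\leq t\leq1$, where $R_t$ makes up the fraction $t$ of the tower. Define $U_t$ in the same way as $U$, but with $\sigma$ and $\tau$ replaced by the identity outside $R_t$. Then $U_0=T$ and $U_1=U$. Each of $U_t$ and $U_{t'}$ is obtained from the other using two shuffles, whose displacements are less than $N$ in absolute value and vanish outside a set of measure at most $|t-t'|$. By Lemma \ref{LEM GEN}(ii) and \eqref{EQ SMALL}, the function $t\mapsto\rok(U_t)$ is continuous. So $\E(T)$ contains every number between $\rok(T)$ and $\rok(U)$. Now let $k\to\infty$.
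\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{INTRO MAIN}]
Every bounded rewiring $U$ of $T$ satisfies $f(T)=f(U)\leq\rok(U)<\infty$. So $\E(T)\subseteq[\max(f(T),0),\infty)$.

Neither $f(T)$ nor $\E(T)$ changes under a bounded rewiring. By Proposition \ref{PROP ERG} we may therefore assume that $T^a$ is ergodic. By Theorem \ref{THM SEWARD} there is a finite generating partition $\alpha$. For $n\geq1$ and $s\in S_0$, both $\alpha_n$ and $\alpha_n\circ T^s$ refine $\alpha$, and so $I(T,\alpha_n)\geq\sH(\alpha)>0$. Since $F(T,\alpha_n)\to f(T)$, Proposition \ref{PROP DOWN} shows that $\inf\E(T)\leq\max(f(T),0)$, and that $0\in\E(T)$ if $f(T)<0$. Finally, if $f(T)$ is finite, then Proposition \ref{PROP UP} applies to every bounded rewiring of $T$. Hence $\E(T)$ contains every number larger than one of its elements. This gives (ii) and (iii).
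\end{proof}

\begin{proof}[Proofs of Corollaries \ref{INTRO KRIEGER}, \ref{INTRO NEG}, and \ref{INTRO FORMULA}]
Corollary \ref{INTRO KRIEGER} follows from Theorems \ref{INTRO MAIN} and \ref{THM SEWARD}. The action $T\times B_t$ is free and ergodic. Since $F$ is additive under products and $f(B_t)=t$ \cite{B10a}, we have $f(T\times B_t)=f(T)+t$. So Corollary \ref{INTRO NEG} is Theorem \ref{INTRO MAIN} applied to $T\times B_t$. The same theorem gives
$$\inf\E(T\times B_t)-t=\max(f(T),-t),$$
which proves \eqref{EQ FORMULA}. We have seen that $f$ has the properties listed in Corollary \ref{INTRO FORMULA}. If $\Phi$ also has them, then $\Phi(T)+t=\Phi(T\times B_t)\leq\inf\E(T\times B_t)$ for all $t$, and so $\Phi(T)\leq f(T)$.
\end{proof}

For $t>0$ we have $\rok(B_t)=t$, and hence $\E(B_t)=[t,\infty)$. We end by showing that the other alternative in Theorem \ref{INTRO MAIN}(iii) also occurs. The action is a variant of an example of Bowen given at the end of \cite{S12}. The use of $F$ to control the edge density of small sets is familiar from the study of factors of independent processes; see for instance \cite{CHV}.

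\begin{prop}\label{PROP EX}
For every $t\geq0$ there is a free ergodic action $T$ of $G$ with $f(T)=t$ and $\E(T)=(t,\infty)$. In particular, if $t>0$ then $T$ is not boundedly orbit equivalent to $B_t$.
\end{prop}

\begin{proof}
Fix $b\in S_0$, and let $\Gamma$ be the subgroup generated by $a$ and $c=bab^{-1}$. It has rank two and infinite index. Let $\nu$ be a fully supported probability measure on $\N$ with $\sH(\nu)<\infty$. The shift action $T_0$ on $(\N,\nu)^{G/\Gamma}$ is ergodic, and the coordinate $\alpha$ at the coset $\Gamma$ is generating.

Let $V_n$ be the ball of radius $n$ about $\Gamma$ in the Schreier graph of $G/\Gamma$. By independence of the coordinates,
$$F(T_0,\alpha_n)=\Big(|V_n|-\sum_{s\in S}|V_n\cap sV_n|\Big)\sH(\nu).$$
The expression in parentheses is the Euler characteristic of the subgraph induced on $V_n$. For $n\geq1$ this subgraph is connected and carries the whole fundamental group $\Gamma$, so its Euler characteristic is $-1$. Hence $f(T_0)=-\sH(\nu)$. Put $T=T_0\times B_{t+\sH(\nu)}$. This action is free and ergodic, and $f(T)=t$.

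Let $U$ be a bounded rewiring of $T$. By Theorem \ref{INTRO MAIN} and Lemma \ref{LEM LOWER}, it suffices to find a finite partition $\zeta$ with $F(U,\zeta)<0$.

The sets $A_i=\{\alpha=i\}$ are invariant under $T^g$ for $g\in\Gamma$, and $0<\mu(A_i)\to0$. Each $\Gamma$-orbit of $T$ is a $4$-regular tree, with edges given by $T^a$ and $T^c$. It embeds quasi-isometrically in the Schreier tree of $T$, and therefore in that of $U$, with constants independent of the orbit. By the Morse lemma there is $L$ such that every bi-infinite geodesic of such a $4$-regular tree lies within Hausdorff distance $L$ of a unique bi-infinite geodesic of the Schreier tree of $U$. Let $\mathcal F$ be the union of all the geodesics obtained in this way from $\Gamma$-orbits in $A_i$. This is a measurable subgraph of the Schreier graph of $U$. Let $V$ be its vertex set, and put $q=\mu(V)$.

Every vertex of $\mathcal F$ has degree at least $2$ and lies within distance $L$ of $A_i$. Three rays leaving a point $x\in A_i$ in different directions of its $4$-regular tree give three geodesics in $\mathcal F$. These form a tripod, and each passes within distance $L$ of $x$. So the center of the tripod, which has degree at least $3$, is within distance $L$ of $x$. If $C$ is the size of the ball of radius $L$ in $G$, it follows that $q\leq C\mu(A_i)$ and that the vertices of degree at least $3$ have measure at least $\mu(A_i)/C$. Writing $e_s=\mu(V\cap U^sV)$, we get
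$$\sum_{s\in S}e_s\geq\frac12\int_V\deg_{\mathcal F}\,d\mu\geq\Big(1+\frac1{2C^2}\Big)q.$$

Let $\zeta=\{V,X\setminus V\}$. Since $0\leq y\log(q/y)\leq q$ for $0\leq y\leq q$, we have
$$\sH(\zeta)=q\log(1/q)+O(q),\qquad\sH(\zeta\vee\zeta\circ U^s)=(2q-e_s)\log(1/q)+O(q),$$
with absolute implied constants. Therefore
$$F(U,\zeta)=\Big(q-\sum_{s\in S}e_s\Big)\log(1/q)+O(rq)\leq-\frac{q\log(1/q)}{2C^2}+O(rq).$$
As $C$ does not depend on $i$, and $0<q\to0$ as $i\to\infty$, this is negative for large $i$.
\end{proof}

\end{document}
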